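\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\RGO}{\mathsf{R}}
\newcommand{\hRGO}{\widehat{\mathsf{R}}}
\newcommand{\gate}{\mathsf{g}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Read}{\mathtt{Read}}
\newcommand{\Mean}{\mathtt{Mean}}
\newcommand{\mmid}{\,\|\,}
\newcommand{\deq}{\coloneqq}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\polylog}{polylog}
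\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\noise}{noise}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title{Non-Log-Concave Sampling in Fisher Information\\
with Subpolynomial Dimension Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the task of drawing a sample whose law has Fisher information at most $\varepsilon^2$ relative to an $L$-log-smooth distribution on $\R^d$, starting from KL divergence $\KL_0$.
We show that for every $p>0$, this takes $\widetilde O((1+L\,\KL_0/\varepsilon^2)\,d^p)$ gradient queries in expectation.
Chewi and Wibisono obtained $p=1/2$, which was later lowered to $1/3$; the best exponent known for high-accuracy log-concave sampling was $1/5$.
Our bound is explicit in $p$, and when the other parameters are polynomial in $d$, the dimension factor can be taken to be $\exp(O(\sqrt{\log d}\,\log\log d))$.
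The main step is a high-accuracy implementation of the restricted Gaussian oracle, which builds on OpenAI's subpolynomial low-accuracy sampler.
It gives the same dimension dependence for high-accuracy sampling under strong log-concavity or a log-Sobolev inequality.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

How much does the dimension cost when a target distribution is only known to be smooth?
Let $\pi\propto\exp(-f)$ be a distribution on $\R^d$ which is $L$-log-smooth: $f\in C^2$ and $\norm{\nabla^2f}_{\mathsf{op}}\le L$.
Approximating such a target globally is intractable in general.
Balasubramanian et al.~\cite{BCESZ22} therefore proposed to look for a sample whose law $\rho$ has small relative Fisher information,
\[
\FI(\rho\mmid\pi)\deq\E_\rho\norm{\nabla\log(\rho/\pi)}^2\le\varepsilon^2\,,
\]
which plays the role of a small gradient in optimization.
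They achieved this with $O(L^2d\,\KL_0/\varepsilon^4)$ steps of averaged Langevin Monte Carlo, where $\KL_0$ bounds the KL divergence of the initialization from $\pi$.

Chewi and Wibisono~\cite{CW26} used the proximal sampler to obtain a bound of the form
\begin{align}\label{eq:form}
\frac{L\,\KL_0}{\varepsilon^2}\times d^p\times\polylog(\Delta_0,L/\varepsilon^2,d)\,,
\end{align}
where $\Delta_0$ is the initial R\'enyi divergence of order $2$.
The dependence on $L/\varepsilon^2$ nearly matches the lower bound of~\cite{CGLL23}.
The exponent $p$ is that of any \emph{high-accuracy} sampler for well-conditioned log-concave targets, meaning one whose cost is polylogarithmic in the inverse error, measured in R\'enyi divergence.
This gave $p=1/2$, and the sampler of~\cite{CCRZ26} subsequently gave $p=1/3$.
For high-accuracy log-concave sampling in total variation, the exponent has since dropped to $1/4$~\cite{CCLZ26a} and then to $1/5$~\cite{CCLZ26b}.

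At low accuracy much more is known.
OpenAI~\cite{Ope26} proved that for every $p>0$, a strongly log-concave target of condition number $2$ can be sampled to total variation $1/10$ with $C_pd^p$ queries.
Guo et al.~\cite{GYHLTC26} extended this to targets satisfying functional inequalities, with a cost that grows as $C_p(d+1/\delta)^p$ at accuracy $\delta$.
The constants $C_p$ are not quantified.
These samplers do not give~\eqref{eq:form}: the reduction needs $\delta$ to be polynomially small in $\varepsilon$, so they would lose a power of $1/\varepsilon$.
This leaves the following question.
\begin{center}
\emph{Does~\eqref{eq:form} hold with an arbitrarily small exponent $p$?}
\end{center}
We show that it does.

\subsection{Contributions}

Let $\ell\deq\log(8+d+\KL_0+L/\varepsilon^2)$.
Our main result, Theorem~\ref{thm:main}, achieves $\FI\le\varepsilon^2$ with
\begin{align}\label{eq:informal}
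\Bigl(1+\frac{L\,\KL_0}{\varepsilon^2}\Bigr)\times d^p\times\ell^{\,O(p^{-1}\log(1/p))}
\qquad\text{gradient queries in expectation}\,,
\end{align}
for every $p\in(0,1/2]$.
It uses no proximal oracle, and $\Delta_0$ may be infinite.
The implied constant is universal, so $p$ may depend on $d$.
This gives the dimension factor $\exp(O(\sqrt{\log d}\,\log\log d))$; see Corollary~\ref{cor:explicit}.
To our knowledge, no explicit subpolynomial rate was known even for strongly log-concave targets at constant accuracy.

The proof implements the backward step of the proximal sampler, the restricted Gaussian oracle (RGO), to high accuracy (Theorem~\ref{thm:rgo}).
We start from the central idea of~\cite{Ope26}.
The RGO can be written in terms of gradients of Gaussian-smoothed potentials.
These gradients are expensive to estimate, but a measure-preserving ``centering'' flow lets one recursively sample from a \emph{Gaussian centered at} such a gradient.
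Three things are needed to get from this idea to~\eqref{eq:informal}.
\begin{enumerate}
\item \textbf{Discretization of growing order.}
High accuracy requires discretizing the flows to an order $N\gtrsim\log(1/\delta)$ with losses polynomial in $N$.
We obtain the necessary derivative bounds from three commutator identities (Lemma~\ref{lem:key}).
\item \textbf{A recursion that can be refined.}
Our recursion has a tolerance $\theta$ which only decides where it is cut off.
It costs about $\theta^{-p}$ queries, and runs with the same random seeds but different tolerances are close for \emph{every} value of the seeds (Lemma~\ref{lem:recursion}).
A rejection sampler can therefore use a very accurate run while almost never computing it (Lemma~\ref{lem:lazy}).
This is what removes the polynomial dependence on the accuracy.
\item \textbf{From total variation to Fisher information.}
We show that total variation accuracy suffices if the final iterate is smoothed and truncated (Lemma~\ref{lem:tv_to_fi}).
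This removes both $\Delta_0$ and the R\'enyi hypothesis from the reduction of~\cite{CW26}.
\end{enumerate}
The same implementation gives exponent $p$, for every $p>0$, for high-accuracy sampling under a log-Sobolev inequality; see Corollary~\ref{cor:lsi}.

\subsection{A comparison with optimization}

Gradient descent finds an $\varepsilon$-stationary point at a cost that does not depend on the dimension.
The same cannot be expected here.
Zhou and Suzuki~\cite{ZS26} show that sampling to total variation $1/10$ when $I\preceq\nabla^2f\preceq2I$ takes $\exp(\Omega(\log^{1/3}d))$ queries, even given a sample from a constant warm start.
For such targets $\FI\le1/100$ implies $\TV\le1/20$, by the log-Sobolev and Pinsker inequalities.
So, from a single initial sample, the Fisher information problem needs $\exp(\Omega(\log^{1/3}d))$ queries already for constant $L$, $\KL_0$, and $\varepsilon$.
Our upper bound has the same form, with $1/2+o(1)$ in place of $1/3$.

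\subsection{Additional related work}

The closest work on the algorithmic side is~\cite{Ope26}.
We take from it the use of Gaussian transport, the stationary centering flow, the recursive evaluation of noisy conditional means, the Appell polynomial argument of Lemma~\ref{lem:derivs}, and the descent by variance halving.
We claim no novelty for these, although we prove the versions that we use.
That work fixes all approximation orders, bounds derivative tensors under every split of their indices, and absorbs noise by translating random seeds.
We use a one-index bound, and we absorb noise by averaging and by evaluating arguments afresh.

Combining Gaussian smoothing with Picard iteration is due to~\cite{CCLZ26a}, and polynomial collocation was used for sampling in~\cite{LSV18}.
The transport map is the heat flow map of~\cite{KM12}.
Deciding a rejection step from successively finer approximations is the classical series method~\cite{Dev86}.
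Smoothing a sample to control its Fisher information appears in~\cite{CGLL23,CW26}, under a $\chi^2$ hypothesis.

\section{A review of the proximal sampler}

Notation is collected in Appendix~\ref{app:notation}.
For $0<h<1/L$, the RGO at $y\in\R^d$ is the distribution
\[
\RGO^h_y(\dd x)\propto\exp\Bigl(-f(x)-\frac{\norm{x-y}^2}{2h}\Bigr)\,\dd x\,.
\]
The ideal proximal sampler~\cite{LST21} starts from $X_0\sim\rho_0$ and draws $Y_k\sim\N(X_k,hI)$ and then $X_{k+1}\sim\RGO^h_{Y_k}$.
It leaves $\pi$ invariant.
Let $\rho_k$ be the law of $X_k$, and let $\bar\rho_K\deq\frac1K\sum_{k=1}^K\rho_k$.
We rely on two known guarantees.

\begin{theorem}[{\cite[Theorem 1]{CW26}, \cite[Theorem 3]{CCSW22}}]\label{thm:ideal}
If $\pi$ is $L$-log-smooth and $0<h<1/L$, then
\[
\FI(\bar\rho_K\mmid\pi)\le\frac{\KL(\rho_0\mmid\pi)}{h\,(1-Lh/2)\,K}\,.
\]
If $\pi$ also satisfies the log-Sobolev inequality $2\alpha\,\KL(\cdot\mmid\pi)\le\FI(\cdot\mmid\pi)$, then $\KL(\rho_K\mmid\pi)\le(1+\alpha h)^{-2K}\,\KL(\rho_0\mmid\pi)$.
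\end{theorem}

\subsection{Splitting the backward step}

For $0<r<1/L$, define $f_r$ by $e^{-f_r}=e^{-f}*\N(0,rI)$.
Write $g\deq\nabla f$ and $g_r\deq\nabla f_r$, so that $g_r(y)=\E_{\RGO^r_y}g$.
For $r<s<1/L$, let
\[
\RGO^{s,r}_y(\dd x)\propto\exp\Bigl(-f_r(x)-\frac{\norm{x-y}^2}{2\,(s-r)}\Bigr)\,\dd x\,.
\]
Run a Brownian motion from $y$ for time $s$, and reweight it by $e^{-f}$ at its endpoint.
The endpoint then has law $\RGO^s_y$, and the position at time $s-r$ has law $\RGO^{s,r}_y$.
The Markov property gives $\RGO^s=\RGO^{s,s/2}\,\RGO^{s/2}$, where channels act from left to right.
Reweighting does not change the Brownian bridges, so
\begin{align}\label{eq:bridge}
X\sim\RGO^{s,s/4}_y\,,\quad W\sim\N\bigl(X,\tfrac{3s}8I\bigr)
\qquad\Longrightarrow\qquad\tfrac13\,(y+2W)\sim\RGO^{s,s/2}_y\,.
\end{align}

\section{Guarantees with an approximate RGO}

\subsection{Main result}

We count queries to $\nabla f$ and allow exact real arithmetic.
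Algorithms know $L$ and $\KL_0$, and may draw independent samples from $\rho_0$.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following holds.
Let $\pi\propto\exp(-f)$ be $L$-log-smooth on $\R^d$, and let $\KL(\rho_0\mmid\pi)\le\KL_0$.
Let $\varepsilon>0$, $p\in(0,1/2]$, and $\ell\deq\log(8+d+\KL_0+L/\varepsilon^2)$.
With suitable parameters, Algorithm~\ref{alg:main} outputs a sample whose law $\widehat\pi$ satisfies $\FI(\widehat\pi\mmid\pi)\le\varepsilon^2$.
In expectation, it draws at most two samples from $\rho_0$ and makes at most
\[
\Bigl(1+\frac{L\,\KL_0}{\varepsilon^2}\Bigr)\,d^p\,\ell^{\,Cp^{-1}\log(1/p)}
\qquad\text{queries to }\nabla f\,.
\]
\end{theorem}

Section~\ref{ssec:outline} outlines the proof, which is completed in Appendix~\ref{app:main}.
Throughout, $\phi\colon\R\to[0,1]$ is a fixed smooth function with $\phi=1$ on $(-\infty,1]$, $\phi=0$ on $[2,\infty)$, and $|\phi'|\le2$.

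\begin{algorithm}[ht]
\caption{Proximal Sampler with Terminal Smoothing}\label{alg:main}
\begin{algorithmic}[1]
\Require Number of steps $K$, parameter $\delta$, step size $h$ and channel $\hRGO$ from Theorem~\ref{thm:rgo}.
\State Draw $X_0\sim\rho_0$, and draw $k_\star$ uniformly from $\{1,\dots,K\}$.
\For{$k=0,\dots,k_\star-1$}
\State Draw $Y_k\sim\N(X_k,hI)$ and $X_{k+1}\sim\hRGO_{Y_k}$.
\EndFor
\State Draw $X\sim\N(X_{k_\star},\delta^{2/5}I/L)$.
\State With probability $\phi(\delta^{1/40}\norm{\nabla f(X)}/\sqrt L)^2$, \Return $X$. Otherwise start over.
\end{algorithmic}
\end{algorithm}

Taking $p=\log\log d/\sqrt{\log d}$ for large $d$ gives an explicit rate.

\begin{corollary}\label{cor:explicit}
If $\KL_0$ and $L/\varepsilon^2$ are at most $\exp((\log d)^{O(1)})$, then $\FI(\widehat\pi\mmid\pi)\le\varepsilon^2$ can be achieved with
\[
\Bigl(1+\frac{L\,\KL_0}{\varepsilon^2}\Bigr)\exp\bigl(O(\sqrt{\log d}\,\log\log d)\bigr)
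\qquad\text{queries in expectation}\,.
\]
\end{corollary}

\subsection{Consequence for high-accuracy sampling}

By the converse reduction of~\cite{CW26}, an improvement of~\eqref{eq:form} should come with a better log-concave sampler.
We obtain one directly; the proof is in Appendix~\ref{app:main}.

\begin{corollary}\label{cor:lsi}
In the setting of Theorem~\ref{thm:main}, suppose that $2\alpha\,\KL(\cdot\mmid\pi)\le\FI(\cdot\mmid\pi)$, and let $\kappa\deq L/\alpha\ge1$.
For any $\delta\in(0,1)$, one can sample within total variation $\delta$ of $\pi$ with
\[
\kappa\,d^p\,\bigl\{\log(8+d+\kappa+\KL_0+1/\delta)\bigr\}^{Cp^{-1}\log(1/p)}
\qquad\text{queries in expectation}\,.
\]
\end{corollary}

For example, suppose that $I\preceq\nabla^2f\preceq2I$ and the mode is at the origin.
Take $\rho_0=\N(0,I/2)$, $\KL_0=d$, and $\delta=1/20$, and stop the algorithm at $20$ times the bound on its expected cost.
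This shows that the worst-case query complexity studied in~\cite{Ope26,ZS26} is at most $\exp(O(\sqrt{\log d}\,\log\log d))$.

\subsection{Proof outline of Theorem~\ref{thm:main}}\label{ssec:outline}

The first ingredient is the RGO implementation.
It is described in Section~\ref{sec:rgo}, and its proof is completed in Appendix~\ref{app:rgo}.

\begin{theorem}\label{thm:rgo}
There is a universal constant $C$ such that the following holds for every $p\in(0,1/2]$ and every integer $N\ge C\log(2d)$.
There are a step size $h$ with $N^{-Cp^{-1}\log(1/p)}\le Lh\le1/2$ and an algorithm which, for any $L$-smooth $f$ and any $y\in\R^d$, makes at most $d^pN^{C\log(1/p)}$ queries in expectation.
Its output law $\hRGO_y$ satisfies
\[
\TV(\hRGO_y,\RGO^h_y)\le e^{-N/40}\qquad\text{whenever }\norm{\nabla f(y)}\le\sqrt L\,e^N\,.
\]
\end{theorem}

By coupling, the law of $X_{k_\star}$ in Algorithm~\ref{alg:main} is then close in total variation to $\bar\rho_K$, whose Fisher information is small by Theorem~\ref{thm:ideal}.
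Since $\bar\rho_K$ is a mixture of RGOs, the next lemma transfers this guarantee to the output.
It is proved in Appendix~\ref{app:tv_to_fi}.

\begin{lemma}\label{lem:tv_to_fi}
Let $\pi\propto\exp(-f)$ be $1$-log-smooth.
Let $\rho$ be a mixture of $L'$-log-smooth distributions, where $L'\ge1$, with $\E_\rho\norm{\nabla f}^2\le M$.
Suppose that $\TV(\nu,\rho)\le\delta$ and $(M+d)\,\delta^{1/20}\le1/10$.
Draw $X\sim\nu*\N(0,\delta^{2/5}I)$ and accept it with probability $\phi(\delta^{1/40}\norm{\nabla f(X)})^2$.
Then $X$ is accepted with probability at least $1/2$, and its law $\widehat\pi$ given acceptance satisfies
\[
\FI(\widehat\pi\mmid\pi)\le4\,\FI(\rho\mmid\pi)+O\bigl((L'd)^2\,\delta^{1/20}\bigr)\,.
\]
\end{lemma}

\section{A high-accuracy implementation of the RGO}\label{sec:rgo}

Rescaling and a cutoff reduce Theorem~\ref{thm:rgo} to the following setting, in which $e^{-f}$ need not be integrable.

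\begin{assumption}\label{ass:bounded}
The integer $N$ is at least a large universal multiple of $\log(2d)$.
With $B\deq\sqrt d+N$, we have $\norm{\nabla^2f}_{\mathsf{op}}\le1$ and $\norm{\nabla f}\le B$ everywhere.
\end{assumption}

\subsection{Key lemma: Transport and centering by finite expressions}

An \emph{expression} is a finite formal object, defined recursively by
\begin{align}\label{eq:expr}
E=a+\sum_{i=1}^nc_i\,\gate_{r_i}(E_i)\,,
\end{align}
where $n\ge0$, the \emph{offset} $a$ lies in $\R^d$, the $c_i$ are scalars, and the $E_i$ are expressions.
We call $\gate_{r_i}(E_i)$ a \emph{gate} of \emph{scale} $r_i$.
The \emph{value} of $E$ is $[E]\deq a+\sum_ic_i\,g_{r_i}([E_i])$.
We set $\wid(E)\deq n$ and $\mass(E)\deq\sum_i|c_i|$; both refer only to the outermost sum.
The \emph{nodes} of $E$ are $E$ itself (the root) and the arguments of its gates at all depths.

A \emph{template} is an expression whose offsets are linear combinations of vector variables.
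To substitute~\eqref{eq:expr} for a variable $y$, replace each occurrence of $\lambda y$ by $\lambda a+\sum_i\lambda c_i\,\gate_{r_i}(E_i)$.

Let $w=(w_1,\dots,w_N)$ be the Gauss--Legendre weights on $[0,1]$, which are positive and sum to one.
The following lemma is proved in Appendix~\ref{app:key}.

\begin{lemma}\label{lem:key}
There is a universal integer $C_1\ge4$ such that the following holds under Assumption~\ref{ass:bounded}, with $P\deq N^{C_1}$.
Let $0<q\le1/2$, let $e^{-N}\le s\le\beta\le q^2/(4P)$, and put $\tau\deq\sqrt s/\beta$.
There are templates $\Psi_0(x,y)$ and $\Psi_1(x,y,z),\dots,\Psi_N(x,y,z)$, not depending on $f$, with these properties.
\begin{enumerate}
\item[(a)] The root offset is $x$.
Every gate has a scale $r\in[q^2s,s]$, and its argument has an offset $(1-\lambda)\,x+\lambda y+bz$ with $0\le\lambda\le r/s$ and $b\in\R$.
\item[(b)] Every node has width at most $P$ and mass at most $P\beta/q^2$.
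In $\Psi_0$, every node has mass at most $Ps$.
\item[(c)] For every $y\in\R^d$, if $x\sim\N(y,(1-q^2)\,sI)$ and $z\sim\N(0,I)$ are independent, then
\[
W_1\bigl([\Psi_0],\,\RGO^{s,q^2s}_y\bigr)\le Be^{-N}\,,\qquad
W_1\Bigl(\tau z+\sum_{i=1}^Nw_i\,g_{q^2s}([\Psi_i]),\;\N(g_s(y),\tau^2I)\Bigr)\le Be^{-N}\,.
\]
\end{enumerate}
\end{lemma}

The last estimate replaces a noisy evaluation of $g_s$ by $N$ evaluations at a smaller scale.
Their arguments contain further gates, which enter with small coefficients and so need less accuracy.

\subsection{Applying the key lemma recursively}

Fix $p\in(0,1/2]$, and set
\begin{align}\label{eq:params}
q_j\deq N^{-(5/4)^j}\,,\quad
\Sigma\deq\sum_{j\ge0}N^jq_j^{p/2}\,,\quad
\Gamma\deq(2P^7\Sigma)^{1/p}\,,\quad
\Lambda\deq P^4\Gamma\,,\quad
h\deq\Lambda^{-2}\,.
\end{align}
The $j$-th term of $\Sigma$ is at most $N^{-j}$ once $j\ge C\log(1/p)$, and the term $j=1$ is at least one.
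Hence
\begin{align}\label{eq:sizes}
1\le\Sigma\le N^{O(\log(1/p))}\,,\qquad1/h\le N^{O(p^{-1}\log(1/p))}\,.
\end{align}
For a scale $r\le h$ and a \emph{level} $j\ge0$, let
\[
s_j\deq(Nq_j)^8\,r\,,\qquad\tau_j\deq\Lambda\sqrt r\,q_j\,,\qquad
v_j=v_j(r)\deq\sum_{i\ge j}\norm w^{2(i-j)}\tau_i^2\,.
\]
Note that $s_0=r$ and $s_{j+1}=q_j^2s_j$.
Let $\Psi^{r,j}_i$ be the template $\Psi_i$ for $(s,q,\tau)=(s_j,q_j,\tau_j)$, with every term $c\,\gate(\cdot)$ rewritten as a sum of $P^5$ copies of $cP^{-5}\,\gate(\cdot)$.
This leaves values and masses unchanged.
The copies will be evaluated independently, which averages out their noise.

In Algorithm~\ref{alg:rec}, $\Read(E,v,\theta)$ aims at $\N([E],vI)$, and $\Mean(r,j,E,\theta)$ aims at $\N(g_{s_j}([E]),v_jI)$.
Each call has its own independent seed $z\sim\N(0,I)$, and $\bar z$ is the projection of $z$ onto the centered ball of radius $B$.

\begin{algorithm}[ht]
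\caption{Noisy Evaluation of an Expression}\label{alg:rec}
\begin{algorithmic}[1]
\Statex $\Read(E,v,\theta)$, for $E=a+\sum_ic_i\,\gate_{r_i}(E_i)$:
\State \Return $a+\sum_ic_i\,\Mean(r_i,0,E_i,\theta)+\bigl(v-\sum_ic_i^2\,v_0(r_i)\bigr)^{1/2}\,\bar z$.
\Statex
\Statex $\Mean(r,j,E,\theta)$:
\State If $\theta\ge1$, \Return $0$.
\State $x\gets\Read\bigl(E,\,(1-q_j^2)\,s_j,\,\Gamma\theta/\sqrt{q_j}\bigr)$.
\State If $q_j\le\theta$, \Return $\nabla f(x)$.\label{line:query}
\State \Return $\tau_j\bar z+\sum_{i=1}^Nw_i\,\Mean\bigl(r,\,j+1,\,\Psi_i^{r,j}(x,E,z),\,\theta\bigr)$.\label{line:recurse}
\end{algorithmic}
\end{algorithm}

The seeds and the tolerance $\theta$ affect the expressions only through their offsets.
Increasing $\theta$ therefore just prunes the recursion tree.
We attach the seeds to positions in this tree, so that runs with different tolerances share them.
The next lemma is proved in Appendix~\ref{app:recursion}.

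\begin{lemma}\label{lem:recursion}
Under Assumption~\ref{ass:bounded}, let $e^{-N/4}\le s\le h$, and let $\Psi_0$ be the template for $q=1/2$ and $\beta=s$.
Fix $x,y\in\R^d$.
For $\theta\ge\theta_\star\deq e^{-N/32}$, let $A_\theta\deq\frac2{\sqrt s}\,\Read(\Psi_0(x,y),s/8,\theta)$.
Then $A_\theta$ is well defined, and:
\begin{enumerate}
\item[(i)] computing $A_\theta$ takes at most $2P\Sigma\,\theta^{-p}$ queries;
\item[(ii)] $\norm{A_\theta-A_{\theta_\star}}\le B\theta$ for every value of the seeds;
\item[(iii)] $W_1\bigl(A_\theta,\,\N(\frac2{\sqrt s}\,[\Psi_0(x,y)],\frac12I)\bigr)\le2B\theta$.
\end{enumerate}
\end{lemma}

\subsection{Removing the cost of accuracy}

Computing $A_{\theta_\star}$ would be too expensive.
By~\eqref{eq:bridge}, however, we only need a Gaussian centered at $A_{\theta_\star}$.
Property~(ii) lets us draw it while computing $A_\theta$ only with probability $O(B^2\theta)$.
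The following lemma, proved in Appendix~\ref{app:lazy}, makes this precise.

\begin{lemma}\label{lem:lazy}
Let $N$ and $B$ be as in Assumption~\ref{ass:bounded}, and let $a\in\R^d$.
Suppose that for each $k\ge0$, a vector $a_k$ with $\norm{a_k-a}\le2^{-k}/B$ can be computed with at most $M2^{k/2}$ queries.
Then one can sample within total variation $e^{-N}$ of $\N(a,I)$ with $O(M)$ queries in expectation.
\end{lemma}

Together, these lemmas implement $\RGO^{s,s/2}$.
We apply this for $s=h,h/2,\dots$ until the remaining RGO is essentially Gaussian.

\section{Conclusion}

No fixed power of the dimension is needed for Fisher information guarantees, even with the near-optimal dependence $\widetilde O(1/\varepsilon^2)$ on the precision.
The same holds for high-accuracy log-concave sampling.
The constants in our exponents are large, and the algorithm is not meant to be practical.

Two questions remain.
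The dimension factor lies between $\exp(\Omega(\log^{1/3}d))$ and $\exp(\log^{1/2+o(1)}d)$, and we do not know the right power of $\log d$.
We also do not know whether the power of $\ell$ in Theorem~\ref{thm:main} can be made independent of $p$.

\appendix

\section{Notation and definitions}\label{app:notation}

The norm $\norm\cdot$ of a vector or tensor is the Euclidean (Hilbert--Schmidt) norm.
Constants denoted by $C$, or hidden in $O(\cdot)$ and $\lesssim$, are universal.
We write $\TV$ for the total variation distance and $W_1$ for the $1$-Wasserstein distance; a random vector in an argument stands for its law.
We use that $W_1$ is convex under mixtures and subadditive over independent sums, and that
\begin{align}\label{eq:w1tv}
\TV\bigl(\mu*\N(0,I),\,\nu*\N(0,I)\bigr)\le W_1(\mu,\nu)\,.
\end{align}
A $\sigma^{-2}$-strongly log-concave distribution has Poincar\'e constant at most $\sigma^2$.
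It puts mass at least $1-e^{-t^2/2}$ within distance $\sigma\,(\sqrt d+t)$ of its mode.
Under Assumption~\ref{ass:bounded}, $N$ exceeds any given universal constant and $B\le e^N$.
Moreover, for $z\sim\N(0,I)$,
\begin{align}\label{eq:clip}
\mathbb P(\norm z>B-1)\le e^{-N}\,,\qquad\E\norm{z-\bar z}\le e^{-N}\,.
\end{align}

\section{Helper results}

\subsection{Moments of the score}

The sub-Gaussianity of the score is well known; we use it in this form.

\begin{lemma}\label{lem:score}
If $\mu=e^{-V}$ is an $L'$-log-smooth probability density, then $\E_\mu\exp(\norm{\nabla V}^2/(4L'))\le2^{d/2}$.
Hence $\E_\mu\norm{\nabla V}^4\lesssim(L'd)^2$, and $\E_\rho\norm{\nabla V}^2\le L'\,(4\,\KL(\rho\mmid\mu)+2d)$ for every $\rho$.
\end{lemma}
\begin{proof}
We have $V(x-v)\le V(x)-\langle v,\nabla V(x)\rangle+L'\norm v^2/2$ and $\int e^{-V(x-v)}\,\dd x=1$.
Thus $\E_\mu e^{\langle v,\nabla V\rangle}\le e^{L'\norm v^2/2}$.
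Averaging over $v\sim\N(0,I/(2L'))$ gives the first claim.
The second follows by integrating the tail, and the third from the Donsker--Varadhan inequality.
\end{proof}

\subsection{Derivatives of the smoothed gradient}

\begin{lemma}\label{lem:derivs}
Under Assumption~\ref{ass:bounded}, let $0<r\le1/2$.
Then $\norm{g_r}\le B$ and $\norm{g_r-g}\le2B\sqrt r$.
For every unit vector $v$ and every $j\ge1$,
\[
\norm{\nabla^j\langle v,g_r\rangle}\le2\,j!\,(2/r)^{(j-1)/2}\,.
\]
In particular, $g_r$ is $2$-Lipschitz.
\end{lemma}
\begin{proof}
Let $X\sim\RGO^r_y$, so that $g_r(y)=\E g(X)$.
Integration by parts gives $\E\norm{X-y}^2=rd-r\,\E\langle X-y,g(X)\rangle$.
Hence $\norm{X-y}_{L^2}\le\sqrt{rd}+rB\le2B\sqrt r$, and the first two claims follow.

The density of $\RGO^r_{y+r\vartheta}$ with respect to $\RGO^r_y$ is $e_\vartheta(x)\deq e^{\langle\vartheta,x\rangle}/\E e^{\langle\vartheta,X\rangle}$.
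For a symmetric $j$-tensor $A$ of norm one, consider the polynomial $Q(x)\deq\langle A,\nabla_\vartheta^je_\vartheta(x)|_{\vartheta=0}\rangle$.
Since $\nabla_x^ie_\vartheta=\vartheta^{\otimes i}e_\vartheta$ and $\E e_\vartheta(X)=1$, we have $\E\nabla^iQ(X)=0$ for $0\le i<j$, and $\nabla^jQ=j!\,A$.
The Poincar\'e constant of $\RGO^r_y$ is at most $2r$.
Applying the Poincar\'e inequality $j$ times gives $\norm{Q(X)}_{L^2}\le(2r)^{j/2}j!$.
Applying it once more, to the $1$-Lipschitz function $\langle v,g\rangle$,
\[
r^j\,\bigl\langle A,\nabla^j\langle v,g_r\rangle(y)\bigr\rangle
=\operatorname{Cov}\bigl(Q(X),\langle v,g(X)\rangle\bigr)\le(2r)^{(j+1)/2}\,j!\,.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{app:key}

We define exact transport and centering flows, bound their derivatives of order $N$, and then discretize them.
No implied constant in this appendix depends on $C_1$.

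\subsection{The exact flows}

\paragraph{Transport.}
Fix $y$.
Let $T\deq N$, and define $t_0$ by $1-e^{-2t_0}=q^2$, so that $e^{-N}\le q^2/2\le t_0\le1$.
For $t\in[t_0,T]$, put $r(t)\deq(1-e^{-2t})\,s$ and
\[
V_t(u)\deq f_{r(t)}(y+e^{-t}\sqrt s\,u)\,,\qquad
m_t(u)\deq e^t\,\nabla V_t(u)=\sqrt s\,g_{r(t)}(y+e^{-t}\sqrt s\,u)\,.
\]
Let $\mu_t\propto\exp(-\norm u^2/2-V_t(u))$.
By Mehler's formula, $e^{-V_t}$ is the Ornstein--Uhlenbeck evolution of $e^{-f(y+\sqrt s\,\cdot)}$.
Therefore
\begin{align}\label{eq:pde}
\partial_tV_t=\Delta V_t-\langle u+\nabla V_t,\nabla V_t\rangle\,,\qquad
\E_{\N(0,I)}e^{-V_t}=e^{-f_s(y)}\,.
\end{align}
Differentiating the second identity in $y$ gives $\E_{\mu_t}m_t=\sqrt s\,g_s(y)$.
Together, the two identities give $\partial_t\mu_t+\operatorname{div}(\mu_t\nabla V_t)=0$.
Let $\Phi_t$ be the flow map of $\dot u=e^{-t}m_t(u)$ from time $t$ to time $T$.
It pushes $\mu_t$ forward to $\mu_T$.

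By Lemma~\ref{lem:derivs} and $2/(e^{2t}-1)\le1/t$, for unit vectors $v$ and $j\ge1$,
\begin{align}\label{eq:m_derivs}
\norm{m_t}\le\sqrt s\,B\,,\qquad\norm{\nabla^j\langle v,m_t\rangle}\le2s\,e^{-t}\,j!\,t^{-(j-1)/2}\,.
\end{align}
Thus every function below is smooth, with derivatives of polynomial growth.
This justifies the integrations by parts and the differentiations in $L^2$.

\paragraph{Operators.}
We now work on $\R^{2d}$, with coordinates $\xi=(u,z)$ and measure $\nu_t\deq\mu_t\otimes\N(0,I)$.
Let $\nabla$ be the full gradient, and let $S\deq\nabla^2V_t$, which vanishes outside the $u$ block.
Let $\nabla^*\varphi\deq-\operatorname{div}\varphi+\langle\xi+\nabla V_t,\varphi\rangle$ be the adjoint of $\nabla$ in $L^2(\nu_t)$.
With $\Omega(a,b)\deq(-b,a)$, define
\begin{gather*}
\cL\deq-\nabla^*\nabla\,,\qquad\cD\deq\partial_t+\nabla V_t\cdot\nabla\,,\qquad
(\U_t\varphi)(u,z)\deq\varphi(\Phi_t(u),z)\,,\\
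\cH_t\deq\nabla^*\Omega\nabla=z\cdot\nabla_u-(u+e^{-t}m_t)\cdot\nabla_z\,.
\end{gather*}
The operator $\cH_t$ generates the Hamiltonian flow which preserves $\nu_t$.
The operator $\U_t$ is an isometry from $L^2(\nu_T)$ onto $L^2(\nu_t)$, and $\frac{\dd}{\dd t}\U_t^{-1}\varphi_t=\U_t^{-1}\cD\varphi_t$.
In particular, $\cD\U_t\varphi=0$ if $\varphi$ does not depend on $t$.

\paragraph{Centering.}
Each $\U_t^{-1}\cH_t\U_t$ is a vector field that is divergence free with respect to $\nu_T$.
Hence so is
\begin{align}\label{eq:C}
\cC\deq\frac\beta s\int_{t_0}^Te^t\,\frac{\dd}{\dd t}\bigl(\U_t^{-1}\cH_t\U_t\bigr)\,\dd t
=\frac\beta s\int_{t_0}^Te^t\,\U_t^{-1}\,[\cD,\cH_t]\,\U_t\,\dd t\,.
\end{align}
Write $u_t\deq\Phi_t^{-1}(u)$ and $J_t\deq(D\Phi_t(u_t)-I)\,z$, where $D\Phi_t$ is the Jacobian.
The field $\U_t^{-1}\cH_t\U_t$ has $u$ component $z+J_t$ and $z$ component $-u_t-e^{-t}m_t(u_t)$.
Since $J_T=0$ and $\dot u_t=e^{-t}m_t(u_t)$, the components of $\cC$ are
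\begin{align}\label{eq:C_comp}
\cC u=-\frac\beta s\,\Bigl(e^{t_0}J_{t_0}+\int_{t_0}^Te^tJ_t\,\dd t\Bigr)\,,\qquad
\cC z=\frac\beta s\,\bigl(m_{t_0}(u_{t_0})-m_T(u)\bigr)\,.
\end{align}
They are smooth and grow at most linearly, so $\cC$ generates a global flow $(u(\sigma),z(\sigma))$ which preserves $\nu_T$.
Integrating the second component over $\sigma\in[0,1]$ gives
\begin{align}\label{eq:centering}
\tau z(0)+\frac1{\sqrt s}\int_0^1m_{t_0}\bigl(\Phi_{t_0}^{-1}(u(\sigma))\bigr)\,\dd\sigma
=\tau z(1)+\frac1{\sqrt s}\int_0^1m_T(u(\sigma))\,\dd\sigma\,.
\end{align}
Start the flow from $\nu_T$.
Then $z(1)\sim\N(0,I)$.
By~\eqref{eq:m_derivs} and the Poincar\'e inequality for $\mu_T$ (with constant $2$), the last term of~\eqref{eq:centering} is within $3\sqrt{sd}\,e^{-N}$ of $g_s(y)$ in $L^2$.
So the left-hand side is within $3\sqrt s\,Be^{-N}$ of $\N(g_s(y),\tau^2I)$ in $W_1$.

\subsection{Derivatives along the flows}

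We let the four \emph{letters} $\nabla,\nabla^*,S,\Omega$ act on tensor-valued functions.
The letter $\nabla$ creates an index, $\nabla^*$ contracts a designated index, and $S$ and $\Omega$ multiply on a designated index.
A \emph{word} is a composition of letters.

\begin{lemma}\label{lem:comm}
We have $\cD m_t=-\nabla^*\nabla m_t$, and the operator identities
\[
[\cD,\nabla]=-S\nabla\,,\qquad[\cD,\nabla^*]=-\nabla^*S\,,\qquad
[\cD,S]=2\nabla^*S\nabla-\nabla^*\nabla S-S\nabla^*\nabla-2S-2S^2\,.
\]
In the first two, $S$ acts on the index that is created or contracted.
In the third, $S$ always acts on its original index, and $\nabla^*$ contracts the index created by $\nabla$.
\end{lemma}
\begin{proof}
Differentiating~\eqref{eq:pde} once and twice gives the entrywise identities
\[
\cD(\nabla V_t)=\cL(\nabla V_t)-\nabla V_t\,,\qquad\cD(S)=\cL(S)-2S-2S^2\,.
\]
The first gives the formula for $\cD m_t$, as well as $\cD(\xi+\nabla V_t)=\cL(\nabla V_t)$.
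The first commutator is the product rule.
It implies
\[
[\cD,\nabla^*]\varphi=\sum_{k,l}S_{kl}\,\partial_l\varphi_k+\langle\cL(\nabla V_t),\varphi\rangle=-\nabla^*(S\varphi)\,.
\]
Finally, $[\cD,S]$ is multiplication by $\cD(S)$.
The product rule gives
\[
\cL(S\varphi)=\cL(S)\,\varphi+S\cL\varphi+2\sum_k(\partial_kS)\,\partial_k\varphi\,,\qquad
\nabla^*S\nabla\varphi=-S\cL\varphi-\sum_k(\partial_kS)\,\partial_k\varphi\,.
\]
Hence $\cL(S)\,\varphi=\cL(S\varphi)+S\cL\varphi+2\nabla^*S\nabla\varphi$, which gives the third commutator.
\end{proof}

Let $\omega_t\deq12N^2/\sqrt{\min\{t,1\}}$.
Given a time $t$ and a number $\omega\ge\omega_t$, define
\[
\norm\varphi_n\deq\max_{0\le j\le n}\omega^{-j}\,\norm{\nabla^j\varphi}_{L^2(\nu_t)}\,.
\]

\begin{lemma}\label{lem:letters}
For $n\le3N$ (and $n\ge1$ in the last two inequalities),
\[
\norm{S\varphi}_n\le6s\,e^{-2t}\,\norm\varphi_n\,,\qquad
\norm{\nabla\varphi}_{n-1}\le\omega\,\norm\varphi_n\,,\qquad
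\norm{\nabla^*\varphi}_{n-1}\le2\omega\,\norm\varphi_n\,.
\]
Moreover, $\U_t$ and $\U_t^{-1}$ have norm at most $2$ between the norms $\norm\cdot_n$ at times $T$ and $t$, taken with the same $\omega\ge\omega_t$.
\end{lemma}
\begin{proof}
Let $i\le3N$, so that $(i+1)!\le(4N)^i$.
By~\eqref{eq:m_derivs}, at every point the linear map $v\mapsto\nabla^i(Sv)$ has operator norm at most $2se^{-2t}\,(\omega/(3N))^i$.
The same bound holds when this map is applied to one index of a tensor.
By the Leibniz rule, for $j\le n$,
\[
\norm{\nabla^j(S\varphi)}_{L^2}\le2se^{-2t}\sum_{i=0}^j\binom ji\Bigl(\frac\omega{3N}\Bigr)^i\omega^{j-i}\,\norm\varphi_n
\le2e\cdot se^{-2t}\,\omega^j\,\norm\varphi_n\,.
\]
This is the first inequality, and the second is immediate.

For the third, two integrations by parts give
\[
\norm{\nabla^*\psi}_{L^2}^2=\E\sum_{k,l}\langle\partial_k\psi_l,\partial_l\psi_k\rangle+\E\langle\psi,(I+S)\,\psi\rangle
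\le\norm{\nabla\psi}_{L^2}^2+2\,\norm\psi_{L^2}^2\,.
\]
For $j<n$, the difference $\nabla^j\nabla^*\varphi-\nabla^*\nabla^j\varphi$ consists of the Leibniz terms in which $i\ge1$ derivatives fall on $\xi+\nabla V_t$.
Its $L^2$ norm is at most
\[
\sum_{i=1}^j\binom ji\,2\,\Bigl(\frac\omega{3N}\Bigr)^{i-1}\omega^{j-i}\,\norm\varphi_n\le\omega^j\,\norm\varphi_n\,.
\]
Hence $\norm{\nabla^*\varphi}_{n-1}\le(\omega+\sqrt2+1)\,\norm\varphi_n\le2\omega\,\norm\varphi_n$.

Finally, let $\varphi_{t'}\deq\U_{t'}\varphi$ for $t'\in[t,T]$, and note that $\omega\ge\omega_{t'}$.
By Lemma~\ref{lem:comm}, $\cD\nabla^j\varphi_{t'}=-\sum_{i<j}\nabla^i(S\nabla^{j-i}\varphi_{t'})$.
Therefore
\[
\Bigl|\frac{\dd}{\dd t'}\norm{\nabla^j\varphi_{t'}}_{L^2(\nu_{t'})}\Bigr|
\le\norm{\cD\nabla^j\varphi_{t'}}_{L^2(\nu_{t'})}\le18Ns\,e^{-2t'}\,\omega^j\,\norm{\varphi_{t'}}_n\,.
\]
By Gr\"onwall's inequality, $\norm{\varphi_{t'}}_n$ changes by a factor of at most $e^{9Ns}\le2$ in either direction.
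\end{proof}

\begin{lemma}\label{lem:time}
For $t\in[t_0,T]$,
\begin{align}
\norm{\cD^Nm_t}_{L^2(\nu_t)}+\norm{\cD^N\cH_t\Phi_t}_{L^2(\nu_t)}&\le e^{O(N)}\,\bigl(N^5/\min\{t,1\}\bigr)^N\,,\label{eq:time_D}\\
\norm{\cH_t^Nm_t}_{L^2(\nu_t)}+\norm{\cH_t^N(\Phi_t-u)}_{L^2(\nu_t)}&\le e^{O(N)}\,(N^4/q^2)^N\,,\label{eq:time_H}\\
\norm{\cC^{N+1}\xi}_{L^2(\nu_T)}+\norm{\cC^N\U_{t_0}^{-1}m_{t_0}}_{L^2(\nu_T)}&\le e^{O(N)}\,.\label{eq:time_C}
\end{align}
\end{lemma}
\begin{proof}
The identity $\E_{\mu_t}\langle u,u+\nabla V_t\rangle=d$ gives $\norm u_{L^2(\mu_t)}\le2B$.
By~\eqref{eq:m_derivs} and Lemma~\ref{lem:letters}, the functions $\xi$, $m_t$, and $\Phi_t=\U_tu$ all have $\norm\cdot_{3N}\lesssim B\le e^N$.

For~\eqref{eq:time_D}, take $\omega=\omega_t$.
By Lemma~\ref{lem:comm}, the commutator of $\cD$ with a letter is a signed sum of at most $8$ words of length at most $3$.
Also, $\cD m_t=-\nabla^*\nabla m_t$ and $\cD\Phi_t=0$.
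So if $W$ is a word of length $l$ and $\varphi\in\{m_t,\Phi_t\}$, then $\cD W\varphi$ is a signed sum of at most $8l+1$ terms $W'\varphi$, where $W'$ has length at most $l+2$.
Consequently, each function in~\eqref{eq:time_D} is a sum of at most $(25N)^N$ such terms, with words of length at most $2N+3$.
By Lemma~\ref{lem:letters}, each term has $L^2$ norm $O(B)\,(2\omega_t)^{2N+3}=e^{O(N)}\omega_t^{2N}$.

For the other two bounds, take $\omega=\omega_{t_0}$, so that $\omega^2\le288N^4/q^2$.
Then~\eqref{eq:time_H} follows by iterating $\norm{\cH_t\varphi}_{n-2}\le2\omega^2\norm\varphi_n$.
Next, $[\cD,\cH_t]=-\nabla^*(S\Omega+\Omega S)\nabla$.
By~\eqref{eq:C} and Lemma~\ref{lem:letters},
\[
\norm{\cC\varphi}_{n-2}\le96\,\beta\omega^2\,\norm\varphi_n\lesssim\norm\varphi_n\,,
\]
because $\beta\le q^2/N^4$.
Iterating this gives~\eqref{eq:time_C}.
\end{proof}

\subsection{Tools for the discretization}

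Call a quantity \emph{negligible} if it is at most $e^{O(N)}/N!$.
Each of $B$, $1/s$, $1/q$, and $e^T$ is at most $e^N$, so multiplying by them preserves negligibility.

\paragraph{Interpolation.}
On an interval of length $\Delta$, let $l_1,\dots,l_N$ be the Lagrange basis at the Gauss--Legendre nodes.
We have $\Delta^{-1}\int l_i^2=\Delta^{-1}\int l_i=w_i\le1$.
The Nikolskii and Markov inequalities therefore give $\sum_i|l_i|\le N^2$ and $\sum_i|l_i'|\le2N^4/\Delta$.
Let $\psi$ be a curve in $L^2$, with interpolant $\widehat\psi$.
Rolle's theorem, applied to linear functionals of $\psi$, gives
\[
\norm{\psi-\widehat\psi}_{L^2}\le\frac{\Delta^N}{N!}\,\sup\norm{\psi^{(N)}}_{L^2}\,,\qquad
\norm{\psi'-\widehat\psi'}_{L^2}\le\frac{\Delta^{N-1}}{(N-1)!}\,\sup\norm{\psi^{(N)}}_{L^2}\,.
\]
We say that $\psi$ is \emph{resolved} on the interval if $\sup\norm{\psi^{(N)}}_{L^2}\le e^{O(N)}\Delta^{-N}$.
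The first error is then negligible, and so is the second if $\Delta\ge e^{-O(N)}$.

\paragraph{Regular templates.}
Until the last step, our templates have variables $(u,z)$ and use the functions $m_t$ as gates.
A map into $\R^{2d}$ is described by a pair of templates.
A template is \emph{regular} if:
\begin{itemize}
\item every node has width $N^{O(1)}$ and mass at most $N^{O(1)}\beta/(sq^2)$;
\item every gate argument has an offset $u\cos\eta+z\sin\eta$ with $0\le\eta\le q$.
\end{itemize}
Note that $\beta/(sq^2)\ge1$.
Each $m_t$ is $2s$-Lipschitz, and $\beta/q^2\le1/P$.
If $C_1$ is large, then all masses in a regular template are at most $1/(4s)$, and by induction all gate arguments are $2$-Lipschitz in $(u,z)$.
The value minus the root offset then has Lipschitz constant at most
\begin{align}\label{eq:lip}
4s\times(\text{root mass})\le N^{O(1)}/P\le1/(4N^2)\,.
\end{align}

A template \emph{represents} a map $F$ under a law $\nu$ if its value is negligibly close to $F$ in $L^2(\nu)$.
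If $\widehat F$ represents $F$ under $\nu$, and an $O(1)$-Lipschitz $\widehat G$ represents $G$ under $F_\#\nu$, then $\widehat G\circ\widehat F$ represents $G\circ F$ under $\nu$.
Since the offsets have coefficients in $[-1,1]$, substitution increases the width and mass of a node by at most the root widths and masses of the substituted templates.
A node with zero offset keeps its width and mass.

\begin{lemma}[Picard iteration]\label{lem:picard}
Let $a_\sigma$ be a linear function of a random input, and suppose that
\[
X_\sigma=a_\sigma+\int_{\mathcal I}k(\sigma,\sigma')\,F_{\sigma'}(X_{\sigma'})\,\dd\sigma'\qquad(\sigma\in\mathcal I)\,,
\]
where $k$ is scalar, $\bar k(\sigma)\deq\int|k(\sigma,\cdot)|\le1$, and $\norm{X_\sigma-a_\sigma}_{L^2}\le e^{O(N)}$.
Suppose that $\mathcal I$ is divided into $N^{O(1)}$ intervals on which $\sigma\mapsto F_\sigma(X_\sigma)$ is resolved.
Suppose also that $F_\sigma$ is represented under the law of $X_\sigma$ by a regular template $\widehat F_\sigma$ with zero root offset and all masses at most $M$.

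Then $X_\sigma$ is represented by a template with root offset $a_\sigma$ and root mass at most $N^2M\bar k(\sigma)$.
Its nodes have width $N^{O(1)}$ and mass at most $3N^2M$.
The offsets of its gate arguments are those of the templates $\widehat F_{\sigma'}$, evaluated at $a_{\sigma'}$.
\end{lemma}
\begin{proof}
Let $\sigma_i$ and $l_i$ range over the nodes and basis functions of all the intervals, each $l_i$ extended by zero.
Put $b_i(\sigma)\deq\int k(\sigma,\cdot)\,l_i$, so that $\sum_i|b_i(\sigma)|\le N^2\bar k(\sigma)$.
Define
\[
X^0_\sigma\deq a_\sigma\,,\qquad X^{n+1}_\sigma\deq a_\sigma+\sum_ib_i(\sigma)\,\widehat F_{\sigma_i}(X^n_{\sigma_i})\,.
\]
By~\eqref{eq:lip}, the errors $e_n\deq\sup_\sigma\norm{X^n_\sigma-X_\sigma}_{L^2}$ satisfy $e_{n+1}\le e_n/2+\zeta$ for a negligible $\zeta$.
So $e_n$ is negligible for $n=N^2$.

Since $\widehat F_\sigma$ has zero root offset, the bounds at the root hold for every $n$.
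Any other node of $X^{n+1}_\sigma$ is either a non-root node of some $X^n_{\sigma_i}$, or a node of some $\widehat F_{\sigma_i}$ which has received the root terms of at most two templates from iterate $n$.
The remaining claims follow by induction on $n$.
\end{proof}

\subsection{Construction of the templates}

In each use of Lemma~\ref{lem:picard}, the input and the solution have laws of the form $\mu_t$ or $\nu_t$, so $\norm{X_\sigma-a_\sigma}_{L^2}\lesssim B$.

\begin{enumerate}
\item \textbf{Transport.}
Divide $[t_0,T]$ into $O(N^6)$ intervals $[t,t']$ with $t'-t\le\min\{t,1\}/N^5$.
For $(u,z)\sim\nu_T$, the curves $m_t(u_t)=\U_t^{-1}m_t$ and $J_t=\U_t^{-1}\cH_t\Phi_t-z$ are resolved on these intervals, by~\eqref{eq:time_D}.
Apply Lemma~\ref{lem:picard} to $\dot u=e^{-t}m_t(u)$, with $F_t=\widehat F_t=m_t$ and with the factor $e^{-t}$ placed in the kernel.
Integrating backward from $T$ represents $\Phi_t^{-1}$ under $\mu_T$.
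Integrating forward from $t$ represents $\Phi_t$ under $\mu_t$.
In these templates, all offsets equal $u$, all masses are at most $3N^2$, and the root mass is at most $N^2e^{-t}$.

\item \textbf{Hamiltonian flow.}
Started from $(u,z)\sim\nu_t$, the position along the flow of $\cH_t$ solves
\[
u^\eta=u\cos\eta+z\sin\eta-e^{-t}\int_0^\eta\sin(\eta-\eta')\,m_t(u^{\eta'})\,\dd\eta'\,.
\]
By~\eqref{eq:time_H}, the curves $m_t(u^\eta)$ and $\Phi_t(u^\eta)-u^\eta$ are resolved on $[0,q^2/N^4]$.
On this interval, Lemma~\ref{lem:picard} represents $u^\eta$ by a regular template with masses at most $3N^2$.

\item \textbf{The vector $J_t$.}
Let $(u,z)\sim\nu_T$, and start the Hamiltonian flow at $(u_t,z)\sim\nu_t$, so that $u^\eta\sim\mu_t$.
Then $J_t$ is the derivative of $\Phi_t(u^\eta)-u^\eta$ at $\eta=0$.
Replace it by the derivative of the interpolant, a combination of $N$ values whose absolute coefficients sum to at most $2N^8/q^2$.
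Represent each value by composing the templates for $\Phi_t^{-1}$, $u^\eta$, and $\Phi_t-\mathrm{id}$.
This represents $J_t$ under $\nu_T$, with zero root offset and root mass at most $N^{O(1)}e^{-t}/q^2$.
The template is regular, since only one of the three factors rotates the offsets.

\item \textbf{The centering field.}
In~\eqref{eq:C_comp}, replace $J_t$ under the integral by its interpolant on the partition of Step~1.
Then insert the templates from Steps~1 and~3.
On each interval, the factor $e^t$ cancels the factor $e^{-t}$ in the root masses, up to a constant.
This represents $(\cC u,\cC z)$ under $\nu_T$ by regular templates with zero root offset.

\item \textbf{The centering flow.}
By~\eqref{eq:time_C}, the velocity along the flow of $\cC$ is resolved on $[0,1]$.
Lemma~\ref{lem:picard}, with $a_\sigma=(u,z)$, represents $u(\sigma)$ under $\nu_T$ by a regular template with root offset $u$.
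Composing with Step~1, the same holds for $\Phi_{t_0}^{-1}(u(\sigma))$.
\end{enumerate}

Let $\sigma_1,\dots,\sigma_N$ be the Gauss--Legendre nodes of $[0,1]$.
Let $Z_0$ be the template for $\Phi_{t_0}^{-1}(u)$, and for $i\ge1$ let $Z_i$ be the template for $\Phi_{t_0}^{-1}(u(\sigma_i))$.
Define
\[
\Psi_i\deq y+e^{-t_0}\sqrt s\,Z_i\,,\qquad\text{with}\quad u=\frac{x-y}{e^{-t_0}\sqrt s}\,,
\]
where each gate $m_t(\cdot)$ is rewritten as $\sqrt s\,\gate_{r(t)}(y+e^{-t}\sqrt s\;\cdot\,)$.
No coefficient depends on $f$.

\paragraph{Properties (a) and (b).}
The root offset is $x$, and $r(t)\in[q^2s,s]$.
The argument of a gate of scale $r(t)$ has offset $y+e^{-t}\sqrt s\,(u\cos\eta+z\sin\eta)$, so $\lambda=1-e^{t_0-t}\cos\eta$.
Since $\cos\eta\ge\sqrt{1-q^2}=e^{-t_0}$, we get $0\le\lambda\le1-e^{-t}\le r(t)/s$.
The rewriting multiplies each mass by at most $s$.
This gives (b) for a large enough $C_1$.

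\paragraph{Property (c).}
First let $(u,z)\sim\nu_T$.
Then $y+e^{-t_0}\sqrt s\,\Phi_{t_0}^{-1}(u)$ has law $\RGO^{s,q^2s}_y$, and $[\Psi_0]$ is negligibly close to it in $L^2$.
By~\eqref{eq:time_C}, the integrand on the left of~\eqref{eq:centering} is resolved on $[0,1]$.
So $\tau z+\sum_iw_i\,g_{q^2s}([\Psi_i])$ is negligibly close to the left-hand side of~\eqref{eq:centering}.

In the statement of the lemma, $u\sim\N(0,I)$ instead.
The Gaussian transport and log-Sobolev inequalities give $W_1(\mu_T,\N(0,I))\le\sup\norm{\nabla V_T}\le\sqrt s\,Be^{-N}$.
Both outputs are $4\sqrt s$-Lipschitz in $u$.
Hence both distances in (c) are at most $e^{O(N)}/N!+(3\sqrt s+4s)\,Be^{-N}\le Be^{-N}$.
\qed

\section{Proofs for the RGO implementation}

\subsection{Proof of Lemma~\ref{lem:recursion}}\label{app:recursion}

For $r\le h$, we have $\Lambda\sqrt r\le1$.
Since $q_{j+1}\le q_j/2$ and $\norm w\le1$,
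\[
\beta_j\deq\frac{\sqrt{s_j}}{\tau_j}=\frac{N^4q_j^3}\Lambda\,,\qquad
\sqrt{s_j}\le\tau_j\le q_j\,,\qquad
v_j=\tau_j^2+\norm w^2v_{j+1}\le2\tau_j^2\,,\qquad v_0(r)\le\Lambda^2r\,.
\]
In particular, $s_j\le\beta_j\le q_j^2/(4P)$.
In a call $\Mean(r,j,E,\theta)$, we write $\theta'\deq\Gamma\theta/\sqrt{q_j}$ for the tolerance passed to $\Read$.

\paragraph{Step 1: The recursion is well defined.}
All scales are at most $h$, and all tolerances are at least $\theta_\star$.
Since $q_{N-1}\le\theta_\star$, all levels are below $N$.
Each nested $\Read$ multiplies the tolerance by at least $\Gamma\ge e$.
So the \emph{depth} of a call, meaning the number of $\Mean$ calls on the stack including itself, is at most $N^2$.

We claim that every call has $r\theta^{16}\ge e^{-N}$.
This holds for the gates of $\Psi_0$, whose scales are at least $e^{-N/4}/4$.
A gate created in line~\ref{line:recurse} of $\Mean(r,j,E,\theta)$ has scale at least $s_{j+1}\ge rq_{j+1}^8$.
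It is only ever called with tolerance at least $\theta/\sqrt{q_{j+1}}$, so the claim propagates.
When line~\ref{line:recurse} is reached we have $\theta<q_j$, and thus $s_j\ge r\theta^{16}\ge e^{-N}$.
Hence Lemma~\ref{lem:key} applies, and every node of $\Psi_i^{r,j}$ has width at most $P^6$ and mass at most $P^2q_j/\Lambda$.

For $E$ as in~\eqref{eq:expr}, let $\noise(E)\deq\Lambda^2\sum_ic_i^2r_i$.
Because each term was split into $P^5$ copies, every node of $\Psi^{r,j}_i$ has noise at most
\[
\Lambda^2\,(P^2q_j/\Lambda)^2\,s_j/P^5=s_{j+1}/P\,.
\]
Call a gate \emph{$k$-admissible} if every gate $\gate_{r'}(E')$ within it, including itself, satisfies
\[
\wid(E')\le kP^6\,,\qquad\mass(E')\le kP^2/\Lambda\,,\qquad\noise(E')\le kr'/P\,.
\]
We claim that in a call $\Mean(r,j,E,\theta)$ of depth $k$, the gate $\gate_{s_j}(E)$ is $k$-admissible.
The nodes of $\Psi_0$ have mass at most $Ps$ and noise at most $\Lambda^2P^2s^3\le s/(4P)$, which settles $k=1$.
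The claim clearly passes to the calls made by $\Read$.

It remains to consider $\gate_{s_{j+1}}(\Psi_i^{r,j}(x,E,z))$.
The root of the template has offset $x$, so it receives no terms from $E$.
The argument of a template gate of scale $r'\ge s_{j+1}$ receives the terms of $E$ multiplied by $\lambda$.
Since $\lambda^2\le\lambda\le r'/s_j\le1$, this adds at most $kP^6$ to its width, $kP^2/\Lambda$ to its mass, and $\lambda^2ks_j/P\le kr'/P$ to its noise.
The gates within $E$ are unchanged.
So the new gate is $(k+1)$-admissible, as claimed.

Since $k\le N^2$ and $P\ge N^4$, we get $\noise(E)\le s_j/2\le(1-q_j^2)\,s_j$.
Also $\noise(\Psi_0)\le s/8$.
So the square root in $\Read$ is always real.
Next, $\mass(E)\le N^2P^2/\Lambda$ if $j=0$, and $\mass(E)\le P^2q_{j-1}/\Lambda$ if $j\ge1$.
Since $q_{j-1}=q_j^{4/5}$, both bounds are at most $P^3\sqrt{q_j}/\Lambda$.
Therefore, in every call,
\begin{align}\label{eq:gain}
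\wid(E)\le P^7\,,\qquad\mass(E)\,P\theta'\le\theta\,.
\end{align}
None of this depends on the offsets.
The next three steps allow arbitrary offsets, and they proceed by induction from the leaves of the recursion tree.

\paragraph{Step 2: Cost.}
We claim that a call at level $0$ makes at most $2\Sigma\theta^{-p}$ queries.
This is trivial if $\theta\ge1$.
Otherwise, let $j_\star$ be the first level with $q_{j_\star}\le\theta$.
Through line~\ref{line:recurse}, the call generates $N^j$ calls at each level $j\le j_\star$, and only those at level $j_\star$ execute the query in line~\ref{line:query}.
If $j_\star\ge1$, then $\theta<q_{j_\star-1}\le\sqrt{q_{j_\star}}$, and so $N^{j_\star}\le\Sigma\theta^{-p}$.
This last bound also holds if $j_\star=0$.
By~\eqref{eq:gain} and induction, the number of queries is at most
\[
\Sigma\theta^{-p}+\sum_{j\ge0}N^jP^7\cdot2\Sigma\,\Bigl(\frac{\Gamma\theta}{\sqrt{q_j}}\Bigr)^{-p}
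=\Sigma\theta^{-p}\,\bigl(1+2P^7\Sigma\,\Gamma^{-p}\bigr)=2\Sigma\theta^{-p}\,.
\]

\paragraph{Step 3: Comparison of two tolerances.}
Every output of $\Mean$ has norm at most $B+B\sum_j\tau_j\le2B$.
Suppose that a call at level $j$ computes $x$, and that one of its children at level $j+1$ computes $x_+$.
The child's expression has root offset $x$, so
\[
\norm{x_+-x}\le2B\,P^2q_j/\Lambda+B\sqrt{s_{j+1}}\le Bq_j\,.
\]
Recall that $g$ is $1$-Lipschitz, $\tau_j\le q_j$, and the $w_i$ are convex weights.
Summing over the levels, any call at level $j$ with $\theta<1$ satisfies
\begin{align}\label{eq:tail}
\norm{\Mean(r,j,E,\theta)-g(x)}\le\sum_{i\ge j}2Bq_i\le4Bq_j\,.
\end{align}

Now let $\tilde\theta\le\theta$.
Suppose that $E$ and $\widetilde E$ differ only in their offsets, each by at most $(j+1)\,B\theta$.
We claim that with the same seeds,
\begin{align}\label{eq:pathwise}
\norm{\Mean(r,j,E,\theta)-\Mean(r,j,\widetilde E,\tilde\theta)}\le PB\theta\,.
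\end{align}
If $\theta\ge1$, the left-hand side is at most $2B$.
Otherwise, the two calls compute points $x$ and $\tilde x$.
Since $\theta'\ge(j+1)\,\theta$, the induction hypothesis applies to the calls made by $\Read$.
By~\eqref{eq:gain},
\[
\norm{x-\tilde x}\le(j+1)\,B\theta+\mass(E)\,PB\theta'\le(j+2)\,B\theta\,.
\]
If $q_j\le\theta$, the first call returns $g(x)$.
Applying~\eqref{eq:tail} to the second call bounds the difference by $(j+6)\,B\theta\le PB\theta$.
If $q_j>\theta$, both calls reach line~\ref{line:recurse}.
By Lemma~\ref{lem:key}(a), each new offset is a convex combination of $x$ and the root offset of $E$, plus a multiple of the shared seed.
So all offsets differ by at most $(j+2)\,B\theta$, and~\eqref{eq:pathwise} follows from the induction hypothesis at level $j+1$.

\paragraph{Step 4: The output law.}
We claim that
\begin{align}\label{eq:law}
W_1\bigl(\Mean(r,j,E,\theta),\,\N(g_{s_j}([E]),v_jI)\bigr)\le10\,(N-j)\,B\theta\le PB\theta\,.
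\end{align}
If $\theta\ge1$, the distance is at most $B+\sqrt{v_jd}\le2B$.
Otherwise, note that the calls made by $\Read$ are independent.
By induction, \eqref{eq:clip}, and~\eqref{eq:gain},
\begin{align}\label{eq:read}
W_1\bigl(x,\,\N([E],(1-q_j^2)\,s_jI)\bigr)\le\mass(E)\,PB\theta'+e^{-N}\le2B\theta\,.
\end{align}
If $q_j\le\theta$, then by Lemma~\ref{lem:derivs} the distance in~\eqref{eq:law} is at most
\[
\E\norm{x-[E]}+2B\sqrt{s_j}+\sqrt{v_jd}\le7B\theta\,.
\]

If $q_j>\theta$, condition on $(x,z)$ and apply the induction hypothesis to the $N$ independent children.
It shows that the output is within $10\,(N-j-1)\,B\theta$ in $W_1$ of
\[
\tau_j\bar z+\sum_iw_i\,g_{s_{j+1}}\bigl([\Psi^{r,j}_i(x,[E],z)]\bigr)+\norm w\sqrt{v_{j+1}}\,G\,,
\]
where $G\sim\N(0,I)$ is independent of $(x,z)$.
The masses in $\Psi_i^{r,j}$ are at most $1/4$, its offsets are $1$-Lipschitz in $x$, and its gates are $2$-Lipschitz.
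So its value is $2$-Lipschitz in $x$, and the sum above is $4$-Lipschitz in $x$.
Replacing $x$ by the Gaussian in~\eqref{eq:read}, independently of $z$, costs $8B\theta$.
Replacing $\bar z$ by $z$ costs $e^{-N}$.
By Lemma~\ref{lem:key}(c), the result is within $Be^{-N}$ of $\N(g_{s_j}([E]),v_jI)$.
These three errors sum to at most $10B\theta$, which proves~\eqref{eq:law}.

\paragraph{Conclusion.}
The root of $\Psi_0$ has width at most $P$ and mass at most $Ps$, and $\frac2{\sqrt s}\cdot Ps\cdot PB\theta\le B\theta$.
So (i), (ii), and (iii) follow from Steps~2, 3, and~4 respectively, using~\eqref{eq:clip} once more for (iii).
\qed

\subsection{Proof of Lemma~\ref{lem:lazy}}\label{app:lazy}

In each trial, draw $G\sim\N(0,I)$ conditioned on $\norm G\le B$, and an independent $\zeta\sim\mathrm{Exp}(1)$.
Let $\vartheta\deq1-\langle G,a-a_0\rangle$, which lies in $[0,2]$.
If $\zeta>\vartheta$, output $a_0+G$; otherwise, start a new trial.
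Given $G$, a trial succeeds with probability $e^{-\vartheta}\ge e^{-2}$.
The output therefore has law $\N(a,I)$ conditioned on the ball of radius $B$ around $a_0$.
By~\eqref{eq:clip}, this is within $e^{-N}$ of $\N(a,I)$.

To carry out the test, compute $\vartheta_k\deq1-\langle G,a_k-a_0\rangle$ for $k=0,1,\dots$ until $|\zeta-\vartheta_k|>2^{-k}$.
Since $|\vartheta_k-\vartheta|\le2^{-k}$, the sign of $\zeta-\vartheta_k$ is then that of $\zeta-\vartheta$.
The vector $a_{k+1}$ is needed only if $|\zeta-\vartheta|\le2^{1-k}$, which has probability at most $2^{2-k}$.
The expected cost of a trial is thus at most $M+\sum_{k\ge0}2^{2-k}M2^{(k+1)/2}=O(M)$.
Wald's identity completes the proof.
\qed

\subsection{Proof of Theorem~\ref{thm:rgo}}\label{app:rgo}

\paragraph{Bounded gradients.}
First suppose that Assumption~\ref{ass:bounded} holds, and take $h$ from~\eqref{eq:params}.
For $e^{-N/4}\le s\le h$, we approximate $\RGO^{s,s/2}_y$ as follows.
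Draw $x\sim\N(y,\frac{3s}4I)$ and the seeds for Lemma~\ref{lem:recursion}.
Conditionally on these, apply Lemma~\ref{lem:lazy} with
\[
a=A_{\theta_\star}\,,\qquad a_k=A_{\max\{2^{-k}B^{-2},\,\theta_\star\}}\,,\qquad M=2P\Sigma B^{2p}\,.
\]
Its hypotheses hold by Lemma~\ref{lem:recursion}(i) and (ii), since $p\le1/2$.
Multiply the sample by $\sqrt s/2$ to get $W$, and output $(y+2W)/3$.

By Lemma~\ref{lem:recursion}(iii), Lemma~\ref{lem:key}(c), and~\eqref{eq:w1tv},
\[
\TV\bigl(W,\,\RGO^{s,s/4}_y*\N(0,\tfrac{3s}8I)\bigr)\le e^{-N}+2B\theta_\star+\frac2{\sqrt s}\,Be^{-N}\le3B\theta_\star\,.
\]
By~\eqref{eq:bridge}, the output is within $3B\theta_\star$ of $\RGO^{s,s/2}_y$, for every $y$.

Apply this step with $s=h,h/2,\dots$ for as long as $s\ge e^{-N/4}$, which is at most $N$ times.
Then replace the remaining $\RGO^s_y$ by $\N(y,sI)$.
The Gaussian log-Sobolev inequality gives $\KL(\RGO^s_y\mmid\N(y,sI))\le sB^2/2$, so this costs at most $Be^{-N/8}$ in total variation.
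The total error is at most $4NBe^{-N/32}$.
Since $B^{2p}\le2Nd^p$, the expected number of queries is $O(NM)\le d^pN^{O(\log(1/p))}$ by~\eqref{eq:sizes}.

\paragraph{The general case.}
The statement is invariant under rescaling, so we may assume that $L$ is a small universal constant.
Starting from $y$, run $N$ iterations of $x\mapsto y-h\nabla f(x)$, and call the result $x_0$.
This map is $h$-Lipschitz.
So if $\norm{\nabla f(y)}\le e^N$, then the residual $y'\deq y-h\nabla f(x_0)-x_0$ has norm at most $1$.
Let $F(u)\deq f(x_0+u)-\langle\nabla f(x_0),u\rangle$.
Completing the square shows that $\RGO^h_y$ is the RGO of $F$ at $y'$, translated by $x_0$.

Let $\Pi(u)\deq\phi(\norm u/B)\,u$ and $\widetilde F\deq F\circ\Pi$.
We have $\norm\Pi\le2B$, and the first two derivatives of $\Pi$ have operator norms $O(1)$ and $O(1/B)$.
Since $\nabla F(0)=0$, we also have $\norm{(\nabla F)\circ\Pi}\le2LB$.
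Hence $\norm{\nabla\widetilde F}\lesssim LB$ and $\norm{\nabla^2\widetilde F}_{\mathsf{op}}\lesssim L$, so $\widetilde F$ satisfies Assumption~\ref{ass:bounded}.
One query to $\nabla\widetilde F$ costs one query to $\nabla f$.
We run the algorithm above for $\widetilde F$ at $y'$, and add $x_0$ to its output.
The bound on the cost holds for every $y$.

Suppose that $\norm{y'}\le1$.
The RGOs of $F$ and $\widetilde F$ at $y'$ are $1/(2h)$-strongly log-concave, with modes within distance $2$ of the origin.
Each gives mass at least $1-e^{-N}$ to the centered ball of radius $B$, on which their densities are proportional.
They are therefore within $e^{-N}$ of each other in total variation.
Finally, $4NBe^{-N/32}+e^{-N}\le e^{-N/40}$ when $N\ge C\log(2d)$.
\qed

\section{Proofs for the proximal sampler with an approximate RGO}

\subsection{Proof of Lemma~\ref{lem:tv_to_fi}}\label{app:tv_to_fi}

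In this proof, $\norm\cdot_2$ is the $L^2$ norm for Lebesgue measure.
Let $t\deq\delta^{2/5}$, $b\deq\delta^{-1/40}$, and $\chi\deq\phi(\norm{\nabla f}/b)$, so that $\norm{\nabla\chi}\le2/b$.
Let $\psi_0,\psi_1,\psi_2$ be the square roots of the densities of $\rho$, $\rho*\N(0,tI)$, and $\nu*\N(0,tI)$.
By Markov's inequality, the acceptance probability $Z\deq\norm{\chi\psi_2}_2^2$ satisfies $1-Z\le\delta+2\,(M+td)/b^2\le1/2$.

\paragraph{Second derivatives of mixtures.}
We have
\[
\frac{\Delta\sqrt\rho}{\sqrt\rho}=\frac12\,\frac{\Delta\rho}\rho-\frac14\,\Bigl\|\frac{\nabla\rho}\rho\Bigr\|^2\,.
\]
If $\rho$ is a mixture of $L'$-log-smooth densities $e^{-V}$, then $\nabla\rho/\rho$ and $\Delta\rho/\rho$ are the conditional expectations of $-\nabla V$ and $\norm{\nabla V}^2-\Delta V$ given the sample.
(Such densities and their first two derivatives are uniformly bounded, so we may differentiate under the integral.)
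Jensen's inequality and Lemma~\ref{lem:score} give
\[
\norm{\Delta\sqrt\rho}_2\lesssim L'd\,,\qquad\int\norm{\nabla\rho}\lesssim\sqrt{L'd}\,.
\]
The measure $\rho*\N(0,tI)$ is also such a mixture, and both convolutions are mixtures of $t^{-1}$-log-smooth Gaussians.
Hence
\[
\norm{\Delta\psi_0}_2+\norm{\Delta\psi_1}_2\lesssim L'd\,,\qquad
\norm{\Delta\psi_1}_2+\norm{\Delta\psi_2}_2\lesssim d/t\,.
\]

\paragraph{Interpolation.}
The squared $L^2$ distance between the square roots of two densities is at most the $L^1$ distance between the densities.
Therefore
\[
\norm{\psi_1-\psi_0}_2^2\le\sqrt{td}\int\norm{\nabla\rho}\lesssim d\sqrt{L't}\,,\qquad
\norm{\psi_2-\psi_1}_2^2\le2\delta\,.
\]
By Plancherel's theorem, $\norm{\nabla\psi}_2^2\le\norm\psi_2\,\norm{\Delta\psi}_2$.
Applying this to each of the two differences, with $t=\delta^{2/5}$, gives
\[
\norm{\psi_2-\psi_0}_2+\norm{\nabla(\psi_2-\psi_0)}_2\lesssim L'd\,\delta^{1/20}\,.
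\]

\paragraph{Fisher information.}
Let $\mathcal A\psi\deq2\nabla\psi+\psi\nabla f$, so that $\FI(\psi^2\mmid\pi)=\norm{\mathcal A\psi}_2^2$ for a density $\psi^2$.
We have $\widehat\pi=(\chi\psi_2)^2/Z$, and $\norm{\nabla f}\le2b$ on the support of $\chi$.
Thus
\begin{align*}
\sqrt{Z\,\FI(\widehat\pi\mmid\pi)}
&\le\norm{\chi\,\mathcal A\psi_2}_2+4/b\\
&\le\norm{\mathcal A\psi_0}_2+2\,\norm{\nabla(\psi_2-\psi_0)}_2+2b\,\norm{\psi_2-\psi_0}_2+4/b\\
&\le\sqrt{\FI(\rho\mmid\pi)}+O(L'd\,\delta^{1/40})\,.
\end{align*}
Squaring and using $Z\ge1/2$ gives the claim.
\qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:lsi}}\label{app:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale so that $L=1$.
We may assume that $p\ge1/\ell$: otherwise, run the algorithm with $p=1/\ell$, and use that $d^{1/\ell}\le e$ and that $p^{-1}\log(1/p)$ is decreasing.
Let $N\deq\lceil C_2\ell^2\rceil$ for a large universal constant $C_2$, and take $h$ and $\hRGO$ from Theorem~\ref{thm:rgo}.
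Set
\[
K\deq1+\Bigl\lfloor\frac{16\,\KL_0}{h\varepsilon^2}\Bigr\rfloor\,,\qquad
\delta\deq2Ke^{-N/40}\,,\qquad M\deq4\,\KL_0+2d\,,\qquad L'\deq1+\frac1h\,.
\]
Since $1/p\le\ell\le\sqrt N$,
\begin{align}\label{eq:small}
\max\{K,\,M,\,L',\,d,\,1/\varepsilon\}\le\exp\bigl(O(\sqrt N\log^2N)\bigr)\,,
\end{align}
with an implied constant that does not depend on $C_2$.

Along the ideal proximal sampler, $\KL(\rho_k\mmid\pi)\le\KL_0$ by data processing.
Lemma~\ref{lem:score} then gives $\E\norm{\nabla f(X_k)}^2\le M$, and hence $\E\norm{\nabla f(Y_k)}^2\le2M+d$.
Couple the implemented chain to the ideal one, using maximal couplings for as long as they agree.
By Theorem~\ref{thm:rgo} and Markov's inequality for the ideal chain, they first separate at a given step with probability at most
\[
e^{-N/40}+(2M+d)\,e^{-2N}\le2e^{-N/40}\,.
\]
So the law $\nu$ of $X_{k_\star}$ in Algorithm~\ref{alg:main} satisfies $\TV(\nu,\bar\rho_K)\le\delta$.

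The measure $\bar\rho_K$ is a mixture of RGOs, which are $L'$-log-smooth.
By Theorem~\ref{thm:ideal} and $h\le1/2$, we have $\FI(\bar\rho_K\mmid\pi)\le\varepsilon^2/12$.
If $C_2$ is large, then by~\eqref{eq:small} Lemma~\ref{lem:tv_to_fi} applies and gives
\[
\FI(\widehat\pi\mmid\pi)\le\varepsilon^2/3+O\bigl((L'd)^2\delta^{1/20}\bigr)\le\varepsilon^2\,.
\]
The expected number of attempts is at most $2$.
Each attempt makes at most $1+Kd^pN^{O(\log(1/p))}$ queries in expectation.
The stated bound follows from Wald's identity, the bound $1/h\le N^{O(p^{-1}\log(1/p))}$, and $N\le\ell^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lsi}]
Choose $N$ and $h$ as above, now with $\ell\deq\log(8+d+\kappa+\KL_0+1/\delta)$.
By Theorem~\ref{thm:ideal} and Pinsker's inequality, $\TV(\rho_K,\pi)\le\delta/2$ for some $K\lesssim\kappa\ell/(Lh)$.
Output the $K$-th iterate of the implemented chain.
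By the same coupling, its law is within $2Ke^{-N/40}\le\delta/2$ of $\rho_K$.
The queries are counted as before.
\end{proof}

\end{document}
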